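\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}

\renewcommand{\subsection}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Disjoint Lagrangian spheres in Milnor fibres\\ via branched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In each odd complex dimension $n \geq 35$, we show that a single Milnor fibre can contain arbitrarily many pairwise disjoint Lagrangian spheres. This happens for every isolated hypersurface singularity of sufficiently high multiplicity, and also for every smooth projective hypersurface of sufficiently high degree. The spheres are constructed explicitly, and wind with growing multiplicity around one branched Lagrangian.
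\end{abstract}

\section{Introduction}

\subsection{Disjoint spheres}
The Fermat Milnor fibre of degree $d$ and dimension $n$ is the affine hypersurface $Q_d^n \subset \C^{n+1}$ given by
\begin{equation}
z_0^d + \cdots + z_n^d = 1,
\end{equation}
with the symplectic form inherited from $\C^{n+1}$. Its middle homology has rank $(d-1)^{n+1}$. How many pairwise disjoint Lagrangian spheres does it contain? If $n$ is even, each sphere has selfintersection $\pm 2$, so there are at most $(d-1)^{n+1}$. In any dimension, the same bound holds for the vanishing cycles of a hypersurface with nodes, and Hodge theory gives better ones \cite{varchenko}. How such bounds compare with the situation for arbitrary Lagrangian spheres was raised as an open question by Seidel \cite[Section 1a]{seidel14}.

For odd $n$, Floer theory has produced bounds in a growing list of cases. Abouzaid and Smith \cite{abouzaid-smith} classified the Lagrangian spheres in the $(A_2)$ Milnor fibre as objects of the Fukaya category. Seidel \cite[Theorem 1.2]{seidel12} proved that disjoint spheres in an $(A_m)$ Milnor fibre have different mod $2$ homology classes. He later showed that their rational classes are linearly independent whenever the Hessian of the singularity has rank at least $3$, and that their number is bounded in every Liouville manifold with a dilation \cite[Theorems 1.6 and 1.4]{seidel14} (see \cite{li} for related results under a weaker hypothesis). We will prove that in general, there is no bound at all:

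\begin{theorem} \label{th:main}
For each odd $n \geq 35$ there is a $d_n$ with the following property. If $d \geq d_n$, then for every $r$ the manifold $Q_d^n$ contains $r$ pairwise disjoint Lagrangian submanifolds diffeomorphic to $S^n$.
\end{theorem}

\begin{corollary} \label{th:general}
The same conclusion holds for the Milnor fibre of any $n$-dimensional isolated hypersurface singularity of multiplicity $\geq d_n$, and for any smooth hypersurface of degree $\geq d_n$ in $\C P^{n+1}$.
\end{corollary}

In particular, these manifolds contain disjoint spheres with the same mod $2$ class, and they contain collections of spheres too large to come from the nodes of a hypersurface. Another consequence concerns symplectic mapping class groups:

\begin{corollary} \label{th:mcg}
For $n$ and $d$ as in Theorem \ref{th:main}, $\pi_0(\mathit{Symp}^c(Q_d^n))$ contains $\Z^r$ for every $r$. Hence, none of its finite index subgroups has finite cohomological dimension.
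\end{corollary}

Large families of disjoint Lagrangians are familiar in the non-exact setting, where Chekanov's work gives infinitely many disjoint Hamiltonian isotopic tori in a ball (see the discussion in \cite{bcc}). Our situation is different. Each sphere in $Q_d^n$ is exact, hence non-displaceable, so disjoint spheres are nonzero and mutually orthogonal objects of the Fukaya category. The essential step is to find any Weinstein domain in which that occurs with unbounded cardinality:

\begin{theorem} \label{th:weinstein}
For each odd $n \geq 35$ there is a $2n$-dimensional Weinstein domain, with trivial (complex) tangent bundle, which contains $r$ pairwise disjoint Lagrangian spheres for every $r$.
\end{theorem}

The constant $35$ comes from the method, which says nothing about $n = 3$. We have no estimate for $d_n$. Also, the collections depend on $r$, and we do not claim to produce an infinite one.

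\subsection{Branched Lagrangians}
A train track on a surface carries simple closed curves of arbitrarily high multiplicity. We will use a Lagrangian analogue, based on branched manifolds in the sense of Williams \cite{williams}.

Consider triples $(P,R,f)$, where $P$ is a closed $n$-manifold (possibly disconnected), $f$ is a smooth function on $P$, and $R \subset P \times P$ is an equivalence relation which is a submanifold, with both projections being local diffeomorphisms. Each $(p,p') \in R$ identifies neighbourhoods of $p$ and $p'$, which we think of as two {\em sheets} over a common base. Write $\Delta f(p,p') = f(p) - f(p')$, and define the {\em tangency set} to be
\begin{equation}
C = \{\Delta f = 0, \; d\Delta f = 0\} \subset R.
\end{equation}
This is again an equivalence relation. Set $w(\tau) = \exp(-1/\tau^2)$ for $\tau>0$, and $w(\tau) = 0$ for $\tau \leq 0$.

\begin{definition} \label{th:tame}
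$(P,R,f)$ is {\em tame} if $C$ is compact and the following holds. For each equivalence class of $C$, the sheets through its points have a common system of local coordinates, including functions $\tau_1,\dots,\tau_a,m_1,\dots,m_b$ with $b \leq a$, in which the difference of $f$ on any two sheets is a linear combination, with constant coefficients, of
\begin{equation} \label{eq:monomials}
w(\tau_1)m_1,\;\dots,\;w(\tau_b)m_b,\; w(\tau_{b+1}),\;\dots,\;w(\tau_a).
\end{equation}
\end{definition}

Say that $(P',R',f')$ is {\em carried by} $(P,R,f)$ if $P$ is a union of components of $P'$, on which $R'$ and $f'$ restrict to $R$ and $f$, and if every $p \in P'$ is related to some $q \in P$ such that $\Delta f'$ vanishes identically near $(p,q)$.

\begin{theorem} \label{th:thicken}
For each tame $(P,R,f)$ there is a $2n$-dimensional Weinstein domain $M$ with the following property. Let $(P',R',f')$ be carried by $(P,R,f)$. Suppose that there are functions $f_j \rightarrow f'$ in $C^1$, and a fixed neighbourhood of the tangency set $C' \subset R'$, in which no $\Delta f_j$ has a critical point off the diagonal. Then $P'$ has an exact Lagrangian embedding into $M$.

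If $TP$ has a stable trivialization preserved by $R$, then $TM$ is trivial.
\end{theorem}

This is in the spirit of the thickening of arboreal skeleta \cite{starkston,aen}, although our singularities are not arboreal. The point is that $M$ does not depend on $P'$.

We will apply it with $P$ a sphere, and $P'$ a union of $r$ spheres. There are two ingredients. The first is a family of growing annuli, rolled up by integer translations, together with functions which separate any two distinct sheets (Section \ref{sec:annuli}). It lets one disjoin copies of a manifold wherever there is a circle factor of codimension at least $7$. The use of a two-dimensional lattice, to obtain unboundedly many conditions from finitely many local ones, was suggested by Baumslag's group \cite{baumslag}. The second ingredient is a splitting of $S^n$ into two halves, each covered by commuting circle factors (Section \ref{sec:topology}), somewhat like an $F$-structure \cite{cheeger-gromov}. Only there does the parity of $n$ matter.

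To pass from Theorem \ref{th:weinstein} to Theorem \ref{th:main}, we need an auxiliary statement, which is deduced in Section \ref{sec:stein} from known approximation results in complex analysis:

\begin{proposition} \label{th:embed}
A Weinstein domain of dimension $2n \geq 6$ with trivial tangent bundle has an exact symplectic embedding into $Q_d^n$, for all sufficiently large $d$.
\end{proposition}

\section{Topological background\label{sec:topology}}

\subsection{Four tubes}
All auxiliary functions in this paper are smooth. Fix an even convex function $\phi$ on $\R$ which vanishes exactly on $[-\frac18,\frac18]$, and satisfies $\phi' = 1$ on $[\frac14,\infty)$. Thus $\phi(\frac12) > \frac14$. Put
\begin{equation}
s(x,y) = \phi(x) + \phi(y).
\end{equation}
Fix also a convex function $\zeta \geq 0$ on $(0,\infty)$, which vanishes exactly on $[\frac1{20},\infty)$ and tends to $\infty$ at $0$. On the open annulus $T = \{0 < s < \frac18\} \subset \R^2$, set $\zeta_T = \zeta(s) + \zeta(\frac18-s)$.

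Let $n \geq 35$ be odd. Write points of $\R^n = (\R^2 \times \R^6)^4 \times \R^{n-32}$ as $(b_1,\dots,b_4,\eta)$, with $b_i = (a_i,\xi_i)$. For $c = (c_1,\dots,c_4)$ close to $(1,1,1,1)$, define
\begin{equation} \label{eq:mu}
\mu_i = c_i - \zeta_T(a_i) - |\xi_i|^2 - \Psi_i, \qquad
\Psi_i = |\eta|^2 + \sum_{j \neq i} \Psi(|b_j|).
\end{equation}
Here $\Psi \geq 0$ is convex, unbounded and zero on $[0,2]$, and we set $\mu_i = -\infty$ if $a_i \notin T$. Each $\{\Psi_i \leq c_i\} \subset \R^{n-8}$ is a ball.

We make one change to this. Modify $\Psi_1$, keeping it nonnegative, in a small neighbourhood of a point where $b_2 = b_3 = b_4 = 0$ and $|\eta| = 1$. Do this so that $1$ remains a regular value, and $\{\Psi_1 \leq 1\}$ becomes the boundary connected sum of a ball with standardly embedded copies of
\begin{equation} \label{eq:handles}
S^m \times D^{n-8-m}, \qquad m = 8,10,\dots,n-9.
\end{equation}
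Note that $\mu_2 = \mu_3 = \mu_4 = -\infty$ where the change takes place. Since $\mu_i > -1$ implies $|b_i| < 2$, we have:
\begin{equation} \label{eq:commute}
\text{on $\{\mu_i > -1\}$, the functions $\mu_j$, $j \neq i$, do not depend on $b_i$.}
\end{equation}
We always assume that the hypersurfaces $\{\mu_i = 0\}$ are regular and have normal crossings, which is true for generic $c$. Let $H = \bigcup_i \{\mu_i \geq 0\}$, with corners rounded where necessary.

\subsection{Splitting the sphere}
A {\em standard handlebody} of type $(d_1,\dots,d_l)$ in $S^n$ is the boundary connected sum of tubular neighbourhoods of round spheres $S^{d_j}$, which lie in disjoint balls. Its complement is a standard handlebody of type $(n-1-d_1,\dots,n-1-d_l)$.

\begin{lemma} \label{th:split}
$H \subset \R^n \subset S^n$ is isotopic to a standard handlebody of type $(7,8,\dots,n-8)$. In particular, it is isotopic to the closure of its complement.
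\end{lemma}

\begin{proof}
Let $H^0$ be the corresponding set before the modification of $\Psi_1$, and write $D^2 = \{s \leq \frac1{16}\}$. For nonempty $I \subset \{1,\dots,4\}$, radial retraction shows that $\bigcap_{i \in I} \{\mu_i \geq 0\}$ is homotopy equivalent to its subset $(\partial D^2)^I \times (D^2)^{I^c}$, on which all $\xi_i$ and $\eta$ vanish. Taking unions, we see that $S^7 = \partial((D^2)^4) \subset H^0$ is a homotopy equivalence. Because of the term $|\eta|^2$ in \eqref{eq:mu}, $H^0$ is homeomorphic to $(H^0 \cap \{\eta = 0\}) \times D^{n-32}$. Since $n-32 \geq 3$, its boundary is simply connected. By the $h$-cobordism theorem, $H^0$ is a tubular neighbourhood of a $7$-sphere, which is unknotted for dimension reasons.

Each summand \eqref{eq:handles} attaches a copy of $S^1 \times (S^m \times D^{n-1-m})$ along a neighbourhood of a circle in $\partial H^0$. It lies in a half-tube $S^1 \times (\text{half-ball})$ around that circle, which can be made as thin as desired. Since $\partial H^0$ is simply connected, we can move the circles to round ones, in disjoint small balls. Their framings do not matter, since the standard $S^m \times D^{n-1-m}$ is invariant under rotation of two normal coordinates.

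It remains to identify a ball with one such piece attached (this is Artin spinning). After splitting off a disc factor, we can work in dimension $m+2$, where the piece is $S^1 \times S^m \times D^1$, a solid torus with a neighbourhood of its core removed. Attaching the entire solid torus does not change the ball up to isotopy. Hence, the result is a ball with a neighbourhood of an unknotted circle removed. Its complement in $S^{m+2}$ is a neighbourhood of that circle and a point, so it is a standard handlebody of type $(m,m+1)$. The values of $m$ in \eqref{eq:handles} therefore contribute each of $8,\dots,n-8$ once.
\end{proof}

It follows that there are two orientation-preserving embeddings $\R^n \rightarrow S^n$, under which $H$ has disjoint images $H^\pm$, separated by a product cobordism. We use them as charts on disjoint neighbourhoods $O^\pm$ of $H^\pm$. From now on, a sign $\pm$ attached to a point of $O^+ \cup O^-$ refers to the chart containing it. For small $\delta>0$, transfer $\mu_i$ to both charts near the set $\{\mu_i \geq -\delta\}$, and extend it to a smooth function on $S^n$ which is less than $-\delta$ elsewhere.

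By normal crossings, there is a vector field near $\partial H$ which points inwards along all faces. Combining that with the product structure, and making $\delta$ smaller, we get a function $g$ on $S^n$ and a vector field $X$ on $S^n \setminus (H^+ \cup H^-)$, such that
\begin{equation} \label{eq:product}
Xg > 0, \qquad \pm X\mu_i > 0 \;\text{ wherever } \mu_i \geq -\delta.
\end{equation}

\section{A family of annuli\label{sec:annuli}}

\subsection{Walls and windows}
For real numbers, write $x \sim x'$ if either $x = x'$, or else $x - x' \in \Z$ and both numbers lie in the same component of $\R \setminus [-\frac12,\frac12]$. Apply this coordinatewise to
\begin{equation}
E = \{e = (x,y,z) \in \R^3 : s(x,y) > 0,\; z > 0\}.
\end{equation}
The level sets of $t = s + z$ are open annuli. If $e \sim e'$ are distinct, both have $t > \frac14$, the two values of $t$ differ by an integer, and $\zeta(s)$, $\zeta(z)$ are the same at both points. Near such a pair, we regard $\Delta F = F(e) - F(e')$ as a function of $e$.

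Set $\omega(x) = w(1-x^2)$. The planes $|x| = 1$, $|y| = 1$, $z = 1$ are called {\em walls}. For integers $a,b \geq 1$, introduce coordinates
\[
\bar{x} = x-a, \quad \bar{z} = z-b, \quad u = \bar{x} - \bar{z}, \quad v = \bar{x} + \bar{z}.
\]
Take convex functions $\alpha_1,\alpha_2 \geq 0$, where $\alpha_1$ is even, vanishes on $[-\frac1{10},\frac1{10}]$ and has $\alpha_1(\frac15) > 1$, while $\alpha_2$ vanishes on $[-\frac1{16},\infty)$ and has $\alpha_2(-\frac18) > 1$. Put
\begin{equation}
\Theta = 1 - \alpha_1(u) - (20v)^2 - \alpha_2(y).
\end{equation}
We call $\{\Theta \geq 0\}$ a {\em window}. On it, $|\bar{x}|, |\bar{z}| < \frac18$, $|v| \leq \frac1{20}$ and $y > -\frac18$. Its {\em label} consists of two binary digits, the first being $1$ exactly if $a = 1$, and the second being $1$ exactly if $b = 1$.

Next, set $A = 10 A_1(u) A_2(v) A_3(y)$, where the $A_j$ take values in $[0,1]$ and:
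\begin{itemize}
\item $A_1$ is supported in $|u| < \frac1{10}$, and equals $1$ for $|u| \leq \frac1{20}$;
\item $A_2$ is supported in $|v| < \frac1{20}$, equals $1$ for $|v| \leq \frac1{40}$, and is nonincreasing for $v \geq 0$;
\item $A_3$ is nondecreasing, equals $0$ for $y \leq -\frac1{16}$, and equals $1$ for $y \geq 0$.
\end{itemize}
The support of $A$ lies in the interior of the window. Abbreviate $\omega_x = \omega(1+\bar{x})$ and $\omega_z = \omega(1+\bar{z})$. On each window, define functions $Y$ and $h$ according to its label:
\begin{equation} \label{eq:table}
\begin{array}{c|cccc}
\text{label} & 00 & 10 & 01 & 11 \\ \hline
Y & 0 & w(\Theta) & w(\Theta) & 0 \\
h & 0 & A\omega_x & A\omega_z & A(\omega_x - \omega_z)
\end{array}
\end{equation}
The images of the windows under powers of the rotation $(x,y) \mapsto (-y,x)$ are mutually disjoint, and we call them windows as well. Extend $Y$ and $h$ to them by rotation invariance, and by zero to the rest of $E$. Finally, set
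\begin{equation}
U = (\omega(x),\, \omega(y),\, \omega(z),\, Y,\, 0,\, 0): E \longrightarrow \R^6.
\end{equation}

Equivalent points have the same position with respect to their windows, if any. From the definitions, one reads off that $e \sim e'$ and $U(e) = U(e')$ imply the following:
\begin{itemize}
\item[(U1)] In each coordinate, $e$ and $e'$ either agree, or both have absolute value $\geq 1$.
\item[(U2)] If the points lie in the interiors of windows, the labels are either equal or {\em complementary} (they differ in both digits). In the second case, $\Delta h = \pm A(\omega_x - \omega_z)$.
\item[(U3)] $\Delta U$ and $\Delta h$ vanish to infinite order at $(e,e')$.
\end{itemize}

\subsection{The perturbation}
Take an even function $\chi \geq 0$, supported in $(-\frac32,\frac32)$, nonincreasing in $|x|$, and affine with negative slope on $[\frac34,\frac54]$. Put $\omega_\eps = \omega + \eps^2\chi$. There is an open interval containing $[1,\frac98]$, independent of $\eps>0$, on which $\omega_\eps^2$ is strictly convex.

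Take a staircase function $\sigma$ with $0 \leq \sigma' \leq 3$, such that $\sigma(x) = 1$ for $x \leq \frac54$, and $\sigma(x+1) = \sigma(x)+1$ for $x \geq \frac34$. For $x \geq 0$, define
\[
\ell(x,y) = (1-\beta_0(y))\,x + \beta_0(y)(\sigma(x)+1) + \beta_1(y).
\]
Here $\beta_0,\beta_1$ vanish for $y \leq -\frac12$; $\beta_0$ is nondecreasing, and equals $1$ for $y \geq -\frac14$; and $\beta_1'$ is positive for $y > -\frac12$, and equals $4$ for $y \geq -\frac14$. Then $\partial_x \ell \geq 0$ everywhere, and $\partial_y \ell > 0$ for $y > -\frac12$. Moreover, $\ell(x+1,y) = \ell(x,y)+1$ for $x \geq \frac34$.

Let $\vartheta$ be nondecreasing, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. Define
\[
\begin{aligned}
& \pi_0(x,y) = \vartheta(x) \exp(-\ell(x,y)), \\
& \pi_1 = \pi_0(x,y) + \pi_0(-x,-y), \qquad \pi_2 = \pi_0(y,-x) + \pi_0(-y,x).
\end{aligned}
\]
The perturbed version of $U$ is
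\begin{equation}
U_{\eps,\eps'} = \big(\omega_\eps(x),\, \omega_\eps(y),\, \omega_\eps(z) + \eps' \exp(-z),\, Y,\, \eps\pi_1,\, \eps\pi_2\big).
\end{equation}
Rotation just permutes its components.

\begin{remark}
The picture behind these formulae is as follows. Within one quadrant, two sheets typically have $\Delta U = 0$ on a triangle bounded by three walls, and $|\Delta U|$ grows outside it. A small perturbation must therefore have a minimum. The $\pi_j$ drive that minimum into one corner, which lies in a window. There, $\Delta h$ lowers one wall below the level of the triangle, so that the minimum escapes. The function $Y$ hides this mechanism from pairs of sheets that have no corner in that window.
\end{remark}

\subsection{Absence of critical points}
The next statement is the core of the construction.

\begin{lemma} \label{th:key}
Let $e_0 \sim e_0'$ be distinct points with $U(e_0) = U(e_0')$. Then there is a neighbourhood of this pair in which the following holds, for all sufficiently small $\eps>0$. Set $\tilde{U} = U_{\eps,0}$ if $(x_0,y_0) \neq (x_0',y_0')$, and $\tilde{U} = U_{\eps,\eps'}$ with any $\eps'>0$ otherwise. Then $N = |\Delta\tilde{U}|$ is nowhere zero. Moreover, for any constants $\kappa>0$ and $c$, the functions
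\begin{equation}
F_\pm = \varrho N \pm \Delta h, \qquad \varrho = \kappa\,(c - \zeta(s) - \zeta(z))^{1/2},
\end{equation}
have no critical points along the level sets of $t$, in the region where $0 < \varrho \leq 2$.
\end{lemma}

\begin{proof}
All vector fields below are tangent to the level sets of $t$, and all statements are meant near $e_0$. In a window, $\partial_u$ is taken with $v$ and $y$ fixed. Note that $\varrho$ is constant there.

\smallskip
{\em Case 1: $(x_0,y_0) = (x_0',y_0')$.} By (U2), $\Delta h = 0$. Only the third and fourth components of $\Delta\tilde{U}$ can be nonzero. The absolute value of the third is a positive function of $z$ with negative derivative. If $\Delta Y$ vanishes identically, take any vector field with $dz<0$. Then $N$ has positive derivative, and $\varrho$ is nondecreasing because $z_0 \geq 1$ and $ds>0$.

Otherwise, after a rotation, $e_0$ lies on the boundary of one of the original windows, and the labels differ in the second digit. By (U1) we have $\bar{z} \geq 0$ at $e_0$, so $u \leq v \leq \frac1{20}$. Hence $\partial_u\Theta \geq 0$ nearby, and the same argument works with the vector field $\partial_u$.

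\smallskip
From now on, $(x_0,y_0) \neq (x_0',y_0')$. After a rotation, we may assume that $x_0 > \frac12$ and $y_0 \geq -\frac12$. Consider
\[
X_1 = -\partial_y + \phi'(y)\partial_z, \qquad X_2 = -\partial_y + \phi'(y)\partial_x,
\]
and $\Pi = (\Delta\pi_1)^2 + (\Delta\pi_2)^2$. We claim that
\begin{equation} \label{eq:pi}
\Pi > 0, \qquad X_2\Pi > 0, \qquad X_1 \Pi > 0 \;\text{ if } y_0 > -\tfrac14.
\end{equation}
First, $X_2\ell < 0$. For $y \geq -\frac14$, this is because $X_2\ell = -4 + \sigma'\phi' \leq -1$. For smaller $y$, both terms in $-\partial_y\ell + \phi'\partial_x\ell$ are nonpositive, and at least one is negative. Also, $X_1 \ell = -4$ for $y \geq -\frac14$.

Now, $\Delta\pi_1$ is a constant multiple of $\exp(-\ell)$, and is nonzero if $x \neq x'$ and $y = y'$. If $y \neq y'$, then $\Delta\pi_2$ is a nonzero multiple of $\exp(-y)$. If $y = y'$, it is a multiple of $\vartheta(-y)\exp(-4x)$, which is nondecreasing along $X_2$ and vanishes for $y \geq -\frac14$. This proves \eqref{eq:pi}, and in particular $N > 0$. It also shows that in a window, $\Pi$ depends only on $y$.

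\smallskip
{\em Case 2: $e_0$ lies in a window, and the labels differ in exactly one digit.} By (U2), $e_0$ is on the boundary of the window, so $\Delta h = 0$. Suppose that it is the first digit which differs. Then
\[
N^2 = \omega_\eps(1+\bar{x})^2 + w(\Theta)^2 + (\text{a function of } y).
\]
By (U1), $u \geq -v \geq -\frac1{20}$ at $e_0$, so $\partial_u \Theta \leq 0$ nearby. The first summand has strictly negative $u$-derivative, hence $\partial_u N < 0$. For the second digit, exchange $\bar{x}$ and $\bar{z}$.

\smallskip
{\em Case 3: $e_0$ lies in the support of $A$, and the labels are complementary.} Here $\bar{x},\bar{z} \geq 0$ at $e_0$, so $|u| \leq v < \frac1{20}$, and $A$ is independent of $u$ nearby. We have
\[
N^2 = \omega_\eps(1+\bar{x})^2 + \omega_\eps(1+\bar{z})^2 + B(y),
\]
where $B = (\Delta\omega_\eps(y))^2 + \eps^2\Pi$. For small $\eps$, \eqref{eq:pi} gives $-B' \geq \mathit{const}\cdot\eps^2 > 0$. Exchanging $\bar{x}$ with $\bar{z}$, and $X_1$ with $X_2$, exchanges the two functions $F_\pm$. It is therefore enough to treat
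\[
F = \varrho N + A(\omega_z - \omega_x).
\]
At points with $u > 0$, strict convexity of $\omega_\eps^2$ gives $\partial_u N > 0$. The second summand is nondecreasing in $u$, so $\partial_u F > 0$. For the points with $u \leq 0$, we distinguish according to the position of $e_0$.
\begin{itemize}
\item Suppose that $(\bar{x},\bar{z}) \neq (0,0)$ at $e_0$. We may assume that $u \leq 0$ there, hence $\bar{z} > 0$, and $\omega_z = 0$ nearby. Then $X_1 N^2 = -B' + O(\eps^4) > 0$. Since $X_1 A \leq 0$ and $X_1\omega_x = 0$, we get $X_1 F > 0$.
\item Suppose that $\bar{x} = \bar{z} = 0$ at $e_0$, and $y_0 < \frac18$. Then $X_1 = -\partial_y$. Along it, $N$ has positive derivative, $A$ is nonincreasing, and $\omega_z - \omega_x$ is constant. The last function is $\leq 0$ for $u \leq 0$, so $X_1F > 0$.
\item Suppose that $\bar{x} = \bar{z} = 0$ at $e_0$, and $y_0 \geq \frac18$. Then $A = 10$ and $\phi'(y) \geq 0$. Near the point $1$ we have $|\chi'|\omega \leq \chi|\omega'|$, and therefore
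\[
|\omega_\eps\omega_\eps'| \leq 2\omega_\eps|\omega'| + O(\eps^4).
\]
The error is absorbed by $-B'$, so $X_2 N > -2|\omega'(1+\bar{x})|\,\phi'(y)$. On the other hand, $X_2(A(\omega_z-\omega_x)) = 10|\omega'(1+\bar{x})|\,\phi'(y)$. Since $0 < \varrho \leq 2$, we get $X_2F > 0$.
\end{itemize}

{\em Case 4: all remaining pairs.} Now $\Delta Y$ and $\Delta h$ vanish identically. Call a coordinate {\em active} if its values at $e_0,e_0'$ are different, and the smaller one is $1$. An active coordinate contributes a term to $N^2$ which is a nonincreasing function of that coordinate. An inactive one contributes $O(\eps^4)$ in the $C^1$ norm.

If $x$ is inactive, or if $y_0 < \frac18$, use $X_2$. Otherwise $z$ must be inactive, since we are not in Case 3, and we use $X_1$. The chosen vector field does not increase any active coordinate, and does not decrease $z$. By \eqref{eq:pi}, $N$ has positive derivative for small $\eps$. Finally $\varrho$ is nondecreasing, because $\zeta(s) = 0$ here.
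\end{proof}

\section{Proofs of the main theorems}

\subsection{Stretched spheres}
For real $k \geq 13$, let $\gamma_k$ be a smooth curve in the $(\mu,t)$-plane, consisting of three parts: the ray $\{\mu \leq -\delta,\, t = \frac18\}$; the graph of an increasing function on $(-\delta,0)$, independent of $k$, which rises to $t = \frac16$; and $\{\mu = \zeta(k-t),\; \frac16 \leq t < k\}$. Define
\begin{equation}
L_k = \{(p,t_1,\dots,t_4) \in S^n \times \R^4 : (\mu_i(p),t_i) \in \gamma_k \text{ for all } i\}.
\end{equation}

\begin{lemma}
$L_k$ is a smooth manifold diffeomorphic to $S^n$.
\end{lemma}

\begin{proof}
Parametrize $\gamma_k$ so that its first coordinate is a nondecreasing function $\mu(\varsigma)$, equal to $\varsigma$ outside a compact interval. Its derivative vanishes only where $\mu = 0$. The equations $\mu_i(p) = \mu(\varsigma_i)$ are regular, by normal crossings. They remain regular as $\mu(\varsigma)$ is deformed linearly to $\varsigma$, and at the end they define a graph over $S^n$.
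\end{proof}

Choose a diffeomorphism $T \times [\frac18,\infty) \cong E \cap \{t \geq \frac18\}$ which preserves $t$, is the obvious one at $t = \frac18$, and identifies $\zeta_T$ with $\zeta(s) + \zeta(z)$. To obtain it, stretch the middle part of $T$ radially. If a point of $L_k$ has $t_i \geq \frac16$, then $\mu_i \geq 0$, so $(a_i,t_i)$ determines a point $e_i = (x_i,y_i,z_i) \in E$. Writing $q_i = k-t_i$, the $i$-th equation of $L_k$ becomes
\begin{equation} \label{eq:sphere}
|\xi_i|^2 = c_i - \Psi_i - \zeta(s(x_i,y_i)) - \zeta(z_i) - \zeta(q_i).
\end{equation}

Fix some $k_0 \geq 13$, to be specified shortly, and set
\begin{equation}
P = L_{k_0}, \qquad P' = L_{k_0} \sqcup L_{k_0+1} \sqcup \cdots \sqcup L_{k_0+r-1}.
\end{equation}
Two points of $P'$ are related under $R'$ if $q_i \sim q_i'$ for all $i$, and if the underlying points of $S^n \times \R^4$ differ only by replacing some of the $e_i$ (possibly none) with equivalent points of $E$. Locally, such replacements are translations. They preserve the defining equations, by \eqref{eq:commute} and \eqref{eq:sphere}. Hence $R'$ is an equivalence relation of the required kind. Define
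\begin{equation} \label{eq:f}
f' = \sum_{i=1}^4 \Big( \beta(t_i)\big(\kappa_i \langle U(e_i),\xi_i \rangle + \kappa_i' h(e_i)\big) \pm \kappa_i''\,\omega(q_i) \Big).
\end{equation}
Here, $\beta$ vanishes for $t \leq \frac15$ and equals $1$ for $t \geq \frac14$; the sign is that of the chart; and $\kappa_i,\kappa_i',\kappa_i''$ are constants close to $1$. Let $R$ and $f$ be the restrictions to $P$.

\begin{lemma} \label{th:is-tame}
One can choose $k_0$, $c$ and the constants in \eqref{eq:f}, independently of $r$, so that:
\begin{itemize}
\item[(i)] the tangency set is the set of related pairs with $\Delta\omega(q_i) = 0$ for all $i$, and $U(e_i) = U(e_i')$ whenever $e_i \neq e_i'$; it is compact;
\item[(ii)] $(P,R,f)$ is tame;
\item[(iii)] $(P',R',f')$ is carried by $(P,R,f)$;
\item[(iv)] $TP$ has a stable trivialization preserved by $R$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) $\Delta f'$ is a linear combination of twelve functions, whose coefficients are the constants in \eqref{eq:f}. By Sard's theorem, for almost all coefficients and for all $r$, zero is a regular value of $\Delta f'$ away from the common zero set of those functions. At a point of the tangency set, we therefore have $\Delta\omega(q_i) = 0$ and $\langle \Delta U(e_i),\xi_i \rangle = 0$. By the second equation and \eqref{eq:sphere}, moving $\xi_i$ in the direction $\Delta U(e_i)$ is tangent to $L_k$. The derivative of $\Delta f'$ in that direction is $\kappa_i|\Delta U(e_i)|^2$, which must therefore vanish. The converse follows from (U3).

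On the tangency set, any two equivalent coordinates are equal or have absolute value $\geq 1$. This follows from (U1), and from the same observation for the $q_i$. Hence the set is closed in $P' \times P'$.

(ii) Consider the sheets through one equivalence class of $C$. By \eqref{eq:table} and (U2), the $i$-th summand of \eqref{eq:f} contributes to their differences a linear combination of
\begin{equation} \label{eq:list}
\omega(x)(\kappa\xi^1 + \kappa'A), \quad \omega(y)\xi^2, \quad \omega(z)(\kappa\xi^3 \pm \kappa'A), \quad w(\Theta)\xi^4, \quad \omega(q).
\end{equation}
Here we have dropped the index $i$, written $\xi^j$ for the components of $\xi_i$, and rotated the relevant window, if there is one, into standard position. The sign is determined by whether the labels are $\{10,01\}$ or $\{00,11\}$. A term occurs only if the class lies on the boundary of the support of its first factor, and the coordinate in that factor is taken from a sheet on which this happens. Each term has the form $w(\tau)m$. If $m \neq 0$ at our point, it can be absorbed up to sign, by replacing $\tau$ with $\tau(1-\tau^2\log|m|)^{-1/2}$. What we need, therefore, is that the hypersurfaces $\{\tau = 0\}$ and $\{m = 0\}$ have normal crossings on $P$.

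In $E$, the planes where $x$, $y$ or $z$ is a nonzero integer have normal crossings with the boundaries of the windows. Indeed, at a point of $\{\Theta = 0\}$ with $\bar{x} = 0$ or $\bar{z} = 0$, the function $\alpha_1$ vanishes nearby, so $d\Theta$ is a nonzero combination of $dv$ and $dy$. It is a multiple of $dv$ if $y \geq 1$, and a multiple of $dy$ if $\bar{x} = \bar{z} = 0$ (in which case $y<0$). At other points with $y \geq 1$, it is a nonzero combination of $du$ and $dv$.

For generic $k_0$, normal crossings persist if we add the hypersurfaces $t \in k_0 + \Z$. The functions $m$ in \eqref{eq:list} involve distinct coordinates $\xi^j$, and different $i$ involve disjoint sets of variables. So we have normal crossings in $S^n \times \R^4$. Now $P$ is cut out by the equations \eqref{eq:sphere} for those $i$ with $t_i \geq \frac16$, and is a graph in the other $t_i$. Take all constants in \eqref{eq:f} equal to $1$. For generic $c$, Sard's theorem makes $P$ transverse to all strata. By compactness, this survives a small change of the constants, which we use to achieve (i).

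(iii) Take a point of $L_k$, where $k \geq k_0+1$. For each $i$, at least one of $q_i$, $|x_i|$, $|y_i|$, $z_i$ is greater than $3$. Decreasing one such number by $1$, for each $i$, gives a related point of $L_{k-1}$ at which $f'$ has the same germ. Now iterate.

(iv) Since our charts extend to embeddings of $\R^n$, the manifold $S^n \times \R^4$ has a stable framing which over $O^\pm$ is the coordinate framing. On $T \times [\frac18,\infty)$, the coordinate frame is homotopic to $(\partial_x,\partial_y,\partial_z)$, because the two agree up to a shear along $t = \frac18$. Interpolate between them as $t_i$ goes from $\frac16$ to $\frac14$. The resulting stable framing along $P$ is preserved by $R$. So is the trivialization of the conormal bundle given by the defining equations.
\end{proof}

\subsection{Separating the sheets}
We can now put the pieces together, postponing the proofs of Theorem \ref{th:thicken} and Proposition \ref{th:embed} to the last two sections.

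\begin{proof}[Proof of Theorem \ref{th:weinstein}]
Let $M$ be the Weinstein domain associated to $(P,R,f)$ by Theorem \ref{th:thicken}. We have to produce the functions $f_j$ on $P'$. Set
\[
G = g + \sum_i \pm (t_i - \tfrac18).
\]
Define $\tilde{f}$ by replacing $U$ with $U_{\eps,\eps'}$ in \eqref{eq:f}, and then subtracting $\eps''kG$ on the component $L_k$. Off the diagonal, the tangency set is the disjoint union of three compact pieces, which we consider in turn.

\smallskip
{\em Pairs with $(x_i,y_i) \neq (x_i',y_i')$ for some $i$.} Start with $\eps' = \eps'' = 0$. Vary only $(e_i,\xi_i)$, keeping $t_i$ fixed. By \eqref{eq:commute}, the only constraint is \eqref{eq:sphere}, and up to a constant,
\[
\Delta\tilde{f} = \kappa_i\langle \Delta\tilde{U}(e_i),\xi_i \rangle + \kappa_i'\Delta h(e_i).
\]
Lemma \ref{th:key} says that $\Delta\tilde{U} \neq 0$. Hence there are no critical points with $\xi_i = 0$, since at such points all $\xi_i$-directions are tangent to $L_k$. At a critical point with $\xi_i \neq 0$, the vector $\xi_i$ is proportional to $\Delta\tilde{U}$. Then $e_i$ is a critical point of $F_+$ or $F_-$ along a level set of $t$, with $\varrho = \kappa_i|\xi_i|/\kappa_i' \leq 2$. Lemma \ref{th:key} excludes that.

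By compactness, we get a compact neighbourhood of this piece which contains no critical points, for all small $\eps$. For fixed $\eps$, that remains true when $\eps'$ and $\eps''$ are small enough.

\smallskip
{\em Other pairs with $z_i \neq z_i'$ for some $i$.} The same argument applies, with $\eps'>0$ and $\eps'' = 0$. Again, the conclusion persists for small $\eps''$.

\smallskip
{\em Pairs given by one point of $S^n \times \R^4$, considered as lying on $L_k$ and on $L_l$, with $k<l$.} Here all $k-t_i$ are greater than $\frac12$, and
\[
\Delta\tilde{f} = \sum_i \pm\kappa_i''\,\omega(k-t_i) + \eps''(l-k)G.
\]
Take any $\eps''>0$. If $t_i \geq \frac16$ for some $i$, we are on the vertical part of $\gamma_k$. Then $\partial_{t_i}$ is tangent to $L_k$, and $\pm\partial_{t_i}\Delta\tilde{f} \geq \eps''(l-k) > 0$. If all $t_i$ are less than $\frac16$, the first sum vanishes. In that case $L_k$ is locally a graph over $S^n \setminus (H^+ \cup H^-)$, on which $t_i$ is a nondecreasing function of $\mu_i$, constant for $\mu_i \leq -\delta$. By \eqref{eq:product}, $G$ has positive derivative along the lift of $X$.

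\smallskip
Thus, taking $\eps \gg \eps' \gg \eps'' > 0$ and letting $\eps \rightarrow 0$ gives the required sequence. It follows that $P'$, which consists of $r$ spheres, has a Lagrangian embedding into $M$. The tangent bundle of $M$ is trivial by Lemma \ref{th:is-tame}(iv).
\end{proof}

\subsection{Geometric applications}
Theorem \ref{th:main} follows by combining Theorem \ref{th:weinstein} with Proposition \ref{th:embed}. For its corollaries, recall that the Liouville flow takes disjoint Lagrangians to disjoint Lagrangians. Hence, the existence of $r$ disjoint spheres in a Liouville domain depends only on its completion.

\begin{proof}[Proof of Corollary \ref{th:general}]
Suppose that $F$ has an isolated singularity of multiplicity $d \geq d_n$ at the origin, with lowest order part $F_d$. For small generic $\alpha$ and $\lambda$, the part of $\{F + \alpha\sum z_j^d = \lambda^d\}$ lying in a Milnor ball is a model for its Milnor fibre. Rescale by $\lambda^{-1}$ and let $\lambda \rightarrow 0$. On compact subsets, these hypersurfaces converge to $\{F_d + \alpha\sum z_j^d = 1\}$, which is symplectomorphic to $Q_d^n$. So the Milnor fibre contains a Liouville domain whose completion is $Q_d^n$.

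Smooth projective hypersurfaces of a given degree are all symplectomorphic. The affine part of the Fermat hypersurface, with the Fubini-Study form, again contains a Liouville domain with completion $Q_d^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:mcg}]
The Dehn twists along disjoint spheres $S_1,\dots,S_r$ commute. Grade compactly supported symplectomorphisms so that they are trivial at infinity. The $j$-th twist shifts the grading of $S_j$ by $1-n$ \cite[Lemma 5.7]{seidel00}, and preserves the other graded spheres. If their product with exponents $a_j$ is isotopic to the identity, then $\mathit{HF}^*(S_j,S_j) \cong H^*(S^n)$ is isomorphic to its own shift by $a_j(1-n)$. Hence all $a_j$ vanish.
\end{proof}

\section{Weinstein thickenings}

\subsection{A vector field}
Let $(P,R,f)$ be tame, and $K = P/C$. A function or vector field on $P$ is called {\em invariant} if it is compatible with the local identifications given by some neighbourhood of $C$ in $R$. By a {\em chart} of $K$ we mean coordinates as in Definition \ref{th:tame}, used on all the sheets at once. Since $C$ is compact, the sheets of a small chart form a union of $C$-equivalence classes. Hence, any compactly supported function of the coordinates is invariant, and there are invariant partitions of unity.

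Given a point in a chart, let $\sigma_1,\dots,\sigma_l$ be those of the coordinates $\tau_\nu$, $m_\nu$ which vanish at that point, and let $y$ stand for all the remaining coordinates.

\begin{lemma} \label{th:morse}
There is an invariant function $\psi$, such that each point of $K$ lies in a chart in which one of the following holds:
\begin{itemize}
\item[(A)] $\partial_y\psi \neq 0$ at the point;
\item[(B)] near the point, $\psi = \sum_j \sigma_j^2 + \psi_0(y)$, where $\psi_0$ has a nondegenerate critical point there.
\end{itemize}
\end{lemma}

\begin{proof}
Cover $K$ by finitely many compact subsets of charts. On each sheet, stratify by the hyperplanes $\tau_\nu = 0$, $m_\nu = 0$. A generic invariant function is Morse on each stratum, and at its critical points on a stratum, all the normal derivatives $a_j = \partial\psi/\partial\sigma_j$ are nonzero. So (A) fails at only finitely many points, and we will modify $\psi$ near each of them.

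Set $\psi_0 = \psi|\{\sigma = 0\}$. A $C^1$-small change, which does not affect $\psi_0$, makes $\psi = \sum a_j\sigma_j + \psi_0(y)$ on a small ball. This preserves (A) away from the centre, since the $\sigma_j$-derivatives remain nonzero.

Next, take Morse functions $\psi_j(\sigma_j)$ which equal $\sigma_j^2$ near $0$, equal $a_j\sigma_j$ for $|\sigma_j| \geq \eps$, and differ from $a_j\sigma_j$ by $O(\eps)$. Add $\sum_j (\psi_j - a_j\sigma_j)$ to $\psi$, after multiplying by a fixed cutoff function, which is supported in the ball and equals $1$ near its centre. Where the cutoff is identically $1$, each point satisfies (A) or (B). At any other point of the ball, either some $|\sigma_j|$ is greater than $\eps$, and then $\partial\psi/\partial\sigma_j = a_j + O(\eps)$; or else $d\psi_0$ is bounded away from zero. For small $\eps$, (A) holds in both cases.
\end{proof}

\begin{lemma} \label{th:euler}
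There are invariant vector fields $V$, arbitrarily small in $C^1$, such that
\begin{equation} \label{eq:euler}
V(\Delta f) = \Delta f \quad \text{near } C,
\end{equation}
and $V\psi > 0$ except at finitely many zeros of $V$. These zeros are points of type (B), near which $V$ is given by \eqref{eq:local-v} below.
\end{lemma}

\begin{proof}
Work near a point of $K$, in a chart as in Lemma \ref{th:morse}. Let $I$ be the set of those $\nu$ for which $\tau_\nu$ vanishes at the point. Only the terms of \eqref{eq:monomials} with $\nu \in I$ occur in the difference of two sheets through that point. Indeed, those with $\tau_\nu < 0$ vanish nearby, and those with $\tau_\nu > 0$ have linearly independent differentials.

In case (A), take $X$ to be a constant vector field in the $y$-directions with $X\psi > 0$. In case (B), take $X = \nabla\psi_0 + \sum m_\nu\partial_{m_\nu}$, where the sum is over the $m_\nu$ vanishing at the point. Then $X\tau_\nu = 0$ for $\nu \in I$, and $Xm_\nu = \lambda_\nu m_\nu$ with smooth functions $\lambda_\nu$ (put $\lambda_\nu = 0$ for $\nu > b$). Set
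\begin{equation} \label{eq:local-v}
V = \eps X + \sum_{\nu \in I} (1-\eps\lambda_\nu)\,v_\eps(\tau_\nu)\,\partial_{\tau_\nu}.
\end{equation}
Here $v_\eps$ is odd, positive on $(0,\infty)$, has $C^1$ norm at most $\eps^2$, and equals $\tau^3/2$ near $0$. Since $\tau^3w'(\tau)/2 = w(\tau)$, this vector field satisfies \eqref{eq:euler} near the part of $C$ in question, on which $\tau_\nu \leq 0$ for each term that occurs. For small $\eps$ it also satisfies $V\psi>0$, except at the centre in case (B).

Both conditions are convex. Choose a finite cover by such neighbourhoods, arranged so that each centre of type (B) lies in only one of them. Then patch the local vector fields together, using an invariant partition of unity which is independent of $\eps$.
\end{proof}

\subsection{Gluing}
The domain $M$ will be a quotient of a neighbourhood of the zero-section in $T^*P$.

\begin{proof}[Proof of Theorem \ref{th:thicken}]
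Fix a metric on $P$, and take $V$ from Lemma \ref{th:euler}. Let $\mathcal{U} \subset R$ be a symmetric, relatively compact open neighbourhood of $C$, on whose closure $V$ is invariant and satisfies \eqref{eq:euler}. By that equation, all critical points of $\Delta f$ in $\bar{\mathcal{U}}$ lie in $C$. On the open disc bundle $D_\delta^*P$ of radius $\delta$, make the identifications
\begin{equation} \label{eq:glue}
(p,\alpha) \approx (p',\alpha') \quad \text{if $(p,p') \in \mathcal{U}$ and $\alpha + df(p) = \alpha' + df(p')$.}
\end{equation}
As $\delta \rightarrow 0$, the pairs $(p,p')$ which occur are forced into arbitrarily small neighbourhoods of $C$. Since $C$ is a compact equivalence relation, \eqref{eq:glue} is transitive and closed for small $\delta$. It is locally the graph of a symplectomorphism. Hence the quotient is a Hausdorff symplectic manifold, and the quotient map $\iota$ is a local symplectomorphism. The image of the zero-section is $K$.

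Under \eqref{eq:glue}, the canonical one-form changes by $d\Delta f$, and the function $\langle \alpha,V \rangle$ changes by $V(\Delta f) = \Delta f$. Therefore
\begin{equation}
\theta = \theta_{\mathit{can}} - d\langle \alpha,V \rangle
\end{equation}
descends to the quotient. Its Liouville vector field $Z$ is the sum of the radial vector field and the cotangent lift of $V$. For $V$ small in $C^1$, we have $Z|\alpha|^2 \geq |\alpha|^2$. So $K$ is an attractor for $-Z$, and has a compact neighbourhood $M$ which is a Liouville domain with skeleton $K$.

On $K$, the flow is that of $V$, and $\psi$ is a Lyapunov function. Hence the chain recurrent set of $Z$ consists of its finitely many zeros. Near each zero, choose one sheet, and subtract from $\theta$ the differential of a small positive multiple of $\sum_{\nu \in I} \langle \alpha, \tau_\nu\partial_{\tau_\nu} \rangle$, cut off outside a fixed small ball. This makes the zero hyperbolic.

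By upper semicontinuity, the new chain recurrent set lies in the regions where the cutoff functions equal $1$. In each such region, $|\alpha|^2$ increases strictly off the zero-section, and $\psi$ increases strictly along the zero-section except at the zero. So no other orbit stays there for all time. We now have a Liouville vector field whose chain recurrent set consists of finitely many hyperbolic zeros. Take a smooth Lyapunov function for it \cite{conley}, having $\partial M$ as a regular level set, and add a small multiple of a local quadratic Lyapunov function near each zero. The result is a Morse function which makes $M$ into a Weinstein domain.

Now take $(P',R',f')$ as in the statement. Near each $p \in P'$, use $R'$ to identify $P'$ with an open subset of $P$ on which $f$ agrees with $f'$. Composing with $\iota$ gives a local symplectomorphism $\iota'$, defined near the zero-section of $T^*P'$. By \eqref{eq:glue}, it does not depend on the choices. The same applies to the pullback of $V$, so $(\iota')^*\theta - \theta_{\mathit{can}}$ is exact. Hence, for large $j$, the graph of $d(f_j - f')$ gives an exact Lagrangian immersion $P' \rightarrow M$.

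A double point of that immersion gives an off-diagonal pair in $R'$ at which $d\Delta f_j = 0$. Suppose that such pairs exist for infinitely many $j$, and pass to a subsequence which converges in $P' \times P'$. The corresponding pairs in $\mathcal{U}$ converge to a point of $C$, since the covectors in \eqref{eq:glue} go to zero. So the original pairs converge to a point of $C'$, contrary to the assumption. The immersion is therefore an embedding for large $j$.

Finally, the tangent spaces to the cotangent fibres descend to a Lagrangian subbundle of $TM$. A stable trivialization of $TP$ preserved by $R$ descends to that subbundle. Then $TM$ is stably trivial as a complex vector bundle, and hence trivial, because $M$ has the homotopy type of an $n$-dimensional complex.
\end{proof}

\section{Embedding into hypersurfaces\label{sec:stein}}

\subsection{Tools from complex analysis}
It remains to prove Proposition \ref{th:embed}. We proceed one handle at a time, following the pattern of \cite{ce,forstneric-slapar}. After a Weinstein homotopy, our domain is a regular sublevel set of an exhausting strictly plurisubharmonic Morse function $\rho$ on a Stein manifold $W$, and contains all critical points \cite[Chapter 13]{ce}. We may assume that the critical values are distinct.

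Let $D$ be a regular sublevel set, and $\Gamma$ the stable disc of the next critical point, cut off at $\partial D$. This disc is totally real. We will use the following known facts, in which $\widehat{S}$ stands for the polynomial hull of $S$, and $\mathfrak{h}(S)$ for the closure of $\widehat{S} \setminus S$.
\begin{itemize}
\item[(F1)] Any neighbourhood of $D \cup \Gamma$ contains a regular sublevel set $D' \supset D \cup \Gamma$ of another exhausting strictly plurisubharmonic Morse function with the same critical points, such that $D'$ deformation retracts to $D \cup \Gamma$ \cite[Chapter 8]{ce}. In particular, $D \cup \Gamma$ is holomorphically convex in $W$.
\item[(F2)] A smooth map to $\C^{n+1}$ which is holomorphic near $D$, and has complex linear differential along $\Gamma$, can be approximated on $D \cup \Gamma$, together with its differential, by maps holomorphic near $D \cup \Gamma$ (Mergelyan approximation; see \cite[Section 3.8]{forstneric} or \cite{chenoweth}).
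\item[(F3)] If $S \subset \C^{n+1}$ is compact and polynomially convex, any totally real embedding of a compact manifold of dimension $\leq n$ has a $C^1$-small perturbation, unchanged on the preimage of $S$, whose union with $S$ is polynomially convex \cite[Theorem 1.4]{arosio-wold}.
\item[(F4)] Given a compact totally real submanifold $\Sigma \subset \C^{n+1}$ and bounded open sets $\Omega' \Subset \Omega$, there is a neighbourhood $\Omega''$ of $\Sigma$ with the following property. For compact $S \subset \Omega'$, and $\Sigma'$ sufficiently $C^1$-close to $\Sigma$, the inclusion $\mathfrak{h}(S \cup \Sigma') \subset \Omega' \cup \Omega''$ implies $\mathfrak{h}(S \cup \Sigma') \subset \Omega$ \cite[Proposition 4]{low-wold}.
\end{itemize}
Both (F3) and (F4) allow manifolds with boundary. We also need a simple criterion.

\begin{lemma} \label{th:hull}
Let $S \subset W$ be a holomorphically convex compact set, and $F$ an injective continuous map from $S \cup O$ to $\C^{n+1}$, where $O \subset W$ is open. Suppose that $F$ embeds $O$ holomorphically as a closed submanifold of a Stein Runge domain $\Omega$, and that $\mathfrak{h}(F(S)) \cap F(S) \subset F(O)$. Then $F(S)$ is polynomially convex.
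\end{lemma}

\begin{proof}
By Rossi's local maximum principle \cite{stout}, $\mathfrak{h}(F(S))$ lies in the polynomial hull of its intersection with $F(S)$. Since $\Omega$ is Stein and Runge, that is the same as the hull with respect to holomorphic functions on $\Omega$. By Cartan's theorems, the latter lies in $F(O)$, and holomorphic functions on $W$ extend from $F(O)$ to $\Omega$. Hence this hull is contained in $F(S)$.
\end{proof}

\subsection{The induction}
Use a trivialization of $TW$ to fix an injective complex bundle map $TW \rightarrow W \times \C^{n+1}$. Call a sublevel set {\em embedded} if it has a neighbourhood with a holomorphic embedding $F$ into $\C^{n+1}$, such that the image of the sublevel set is polynomially convex, and $dF$ is homotopic to the fixed map through injective complex bundle maps.

\begin{proof}[Proof of Proposition \ref{th:embed}]
A small sublevel set around the minimum is embedded. Suppose that $D_2$ is embedded by $F$. Take slightly smaller sublevel sets $D \Subset D_1 \Subset D_2$, and let $\Gamma$ be the next stable disc, attached to $D$.

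The set $F(D_2)$ collapses onto a complex of dimension $\leq n$, so its complement is $(n-1)$-connected. Hence $F$ extends over the rest of $\Gamma$ with values in that complement. By Gromov's relative $h$-principle for totally real immersions \cite{gromov}, and general position, we can make the extension a totally real embedding of $\Gamma$, in the formal class determined by our bundle map. By homotopy lifting, its differential extends to an injective complex linear map on $TW|\Gamma$, which agrees with $dF$ near $D_2$ and lies in the prescribed homotopy class. After applying (F3), $F(D_2 \cup \Gamma)$ is polynomially convex, and $F$ is unchanged on $D_2$. Then $\mathfrak{h}(F(D \cup \Gamma)) \subset F(D_2)$, so $F(D \cup \Gamma)$ is polynomially convex by Lemma \ref{th:hull}. The same lemma applies to $F(D)$.

Choose a bounded Stein Runge neighbourhood $\Omega$ of $F(D)$, whose closure is disjoint from $F(\partial D_1)$ and from $F(\Gamma \setminus D_1)$. Use (F2) to approximate $F$ on $D_1 \cup \Gamma$ by a holomorphic embedding $F'$. By upper semicontinuity, the hull of $F'(D \cup \Gamma)$ is as close to $F(D \cup \Gamma)$ as we like. Then (F4) gives $\mathfrak{h}(F'(D \cup \Gamma)) \subset \Omega$. Apply Lemma \ref{th:hull} to the closed submanifold $F'(D_1) \cap \Omega$, to see that $F'(D \cup \Gamma)$ is polynomially convex. Now take $D'$ from (F1), inside a sufficiently small neighbourhood. By Lemma \ref{th:hull} once more, $F'(D')$ is polynomially convex, so $D'$ is embedded.

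After finitely many steps, we obtain an embedded sublevel set $D$ of a new function $\rho$, which contains all the critical points. Its completion is exact symplectomorphic to that of the original domain \cite[Chapter 11]{ce}. The normal line bundle of the embedding is topologically trivial, hence holomorphically trivial. The holomorphic tubular neighbourhood theorem therefore identifies a neighbourhood of $F(D)$ with one of $D \times \{0\}$ in $W \times \C$.

By the Oka-Weil theorem, the last coordinate can be approximated near $F(D)$ by a polynomial. For any $d$ which is at least its degree, perturb it to a generic polynomial of degree $d$. The zero set $Q$ of that polynomial is smooth and transverse to the hyperplane at infinity. It contains a graph over a neighbourhood of $D$, and hence a biholomorphic copy of $D$, which is polynomially convex by Lemma \ref{th:hull}.

Take a smooth plurisubharmonic function $\rho_1 \geq 0$ on $\C^{n+1}$ which vanishes exactly on that copy, is strictly plurisubharmonic elsewhere \cite[Theorem 1.3.8]{stout}, and is an affine function of $|z|^2$ at infinity. Cut off $\rho$ outside a neighbourhood of $D$ in $Q$, and add a large multiple of $\rho_1$. This gives an exhausting strictly plurisubharmonic function on $Q$ which extends $\rho|D$. The resulting Liouville manifold is exact symplectomorphic to $Q_d^n$, since generic polynomials of degree $d$ form a connected family containing the Fermat polynomial. It contains $D$, and hence, using the Liouville flow, the completion of $D$.
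\end{proof}

\end{document}
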